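# The BNS invariant of Artin groups: counterexamples to the Σ¹-conjecture, and undecidability

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Σ¹-conjecture predicts the Bieri–Neumann–Strebel invariant of every Artin group from its defining graph. We disprove it with a four-generator example. We then show that no algorithmic criterion can replace it: it is undecidable whether the commutator subgroup of an Artin group is finitely generated. On the other hand, we prove the conjecture whenever no two edges labelled 4 meet. The method adapts Friedl and Vidussi's detection of non-fibred 3-manifolds by permutation coefficients.

## 1. Introduction

Let $\Gamma$ be a finite simple graph whose edges are labelled by integers $\ge 2$. The Artin group $A_\Gamma$ is generated by the vertices. An edge $\{u,v\}$ with label $\ell$ imposes the relation $uvu\cdots=vuv\cdots$, with $\ell$ letters on each side.

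For a finitely generated group $G$ and a nonzero character $\chi:G\to\mathbb R$, one writes $[\chi]\in\Sigma^1(G)$ if the set $\{\chi\ge0\}$ spans a connected subgraph of the Cayley graph. A subgroup $N\supseteq[G,G]$ is finitely generated if and only if every nonzero character vanishing on $N$ lies in $\Sigma^1(G)$ [BNS].

Let $\chi$ be a character of $A_\Gamma$. An edge $\{u,v\}$ is *dead* if its label is even and at least 4, and $\chi(u)+\chi(v)=0$. The *living subgraph* $\mathrm{Liv}(\chi)$ is obtained by deleting the dead edges and the vertices on which $\chi$ vanishes. It is *dominant* if every deleted vertex is adjacent to a remaining one.

**The Σ¹-conjecture** (Almeida–Kochloukova [AK1], see also [A]). *$[\chi]\in\Sigma^1(A_\Gamma)$ if and only if $\mathrm{Liv}(\chi)$ is connected and dominant.*

### Previous results

Meier and Meier–Meinert–VanWyk [M, MMV] proved that the condition is sufficient and that dominance is necessary. The known cases of the conjecture include:

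- right-angled Artin groups [MV] and trees [MMV];
- connected graphs of circuit rank one [AK1] or two [A];
- certain complete graphs on four vertices [AK2] and certain even Artin groups [Ko].

The most general results are the following two. Escartín-Ferrer and Martínez-Pérez [EM] proved the conjecture when some prime divides $\ell/2$ for every even label $\ell>2$. Escartín-Ferrer [E] proved it for "balanced" graphs, which are defined by a divisibility condition along cycles.

### New results

**Theorem A.** *Partition the vertices of $\Gamma$ into sets $I$ and $J$ that span connected subgraphs. Suppose that all edges between $I$ and $J$ have even labels $\ge4$. Suppose also that these edges contain a cycle in which one label is $\equiv2 \pmod 4$ and all other labels equal 4. Let $\chi=1$ on $I$ and $\chi=-1$ on $J$. Then $\mathrm{Liv}(\chi)$ is disconnected, but $\ker\chi$ is finitely generated. Hence the Σ¹-conjecture is false.*

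The smallest example has generators $a_1,a_2,b_1,b_2$ and relations
$$[a_1,a_2]=[b_1,b_2]=1,\qquad (a_ib_j)^{m_{ij}}=(b_ja_i)^{m_{ij}},\tag{1}$$
where $m_{11}=m_{12}=m_{21}=2$ and $m_{22}=3$. The kernel is generated by $a_1a_2^{-1}$, $b_1b_2^{-1}$ and $a_1b_1$.

**Theorem B.** *No algorithm decides, given $\Gamma$ with labels in $\{2,3,4,6\}$, whether the commutator subgroup of $A_\Gamma$ is finitely generated. No algorithm decides, given such a $\Gamma$ and a character $\chi$ with values $\pm1$ on the vertices, whether $[\chi]\in\Sigma^1(A_\Gamma)$.*

**Theorem C.** *The Σ¹-conjecture holds for $A_\Gamma$ if no two edges labelled 4 share a vertex. In particular, it holds if no label equals 4.*

**Corollary D.** *Let $S\subseteq\{2,3,\dots\}$. The Σ¹-conjecture holds for all Artin groups with labels in $S$ if and only if $S$ does not contain both 4 and a number $4k+2\ge6$.*

Theorem B uses a theorem from a recent preprint of Kazachkov [Ka], stated in §6. The other results do not depend on it.

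### Method

Friedl and Vidussi [FV] cut a 3-manifold along an incompressible surface dual to a character. Suppose the surface group is a proper subgroup of the group of the complement. Separability then gives a permutation module that distinguishes the two groups, and this forces a twisted Alexander polynomial to vanish.

We define a *wall subgroup* of an Artin group, which plays the role of the surface group (§2). We avoid separability by using the permutation module on its cosets, completed as in Sikorav's criterion [Si] (§3). In place of incompressibility we prove a folding criterion (§4). The counterexamples arise when the wall subgroup is the whole kernel.

We use the normal form theorems for free products and HNN extensions [LS], and these standard facts:

- Induced subgraphs define subgroups of $A_\Gamma$ [vdL].
- No standard generator lies in the subgroup generated by the others. This already holds in the Coxeter group.
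- Two-generator Artin groups are torsion-free.
- Inverting all generators defines an automorphism $\theta$ of any Artin group. Hence $\Sigma^1=-\Sigma^1$, and an integral character lies in $\Sigma^1$ exactly when its kernel is finitely generated.

## 2. The wall subgroup and the counterexamples

A *cut graph* is a labelled graph $\Gamma$ with a vertex partition $I\sqcup J$ and a sign $\varepsilon(v)=\pm1$ at each vertex, subject to three conditions:

- Edges with odd labels join vertices of equal sign.
- There is at least one edge between $I$ and $J$. We call such edges *cross edges*.
- Each cross edge $e$ joins vertices of opposite signs and has label $2m_e\ge4$.

We replace each generator $v$ by the *letter* $v^{\varepsilon(v)}$, and regard $I$ and $J$ as sets of letters. Let $\psi$ be the character of $G=A_\Gamma$ that equals 1 on every letter. Let $A$ and $B$ be the Artin groups on $I$ and $J$, and let $K_A$ and $K_B$ be the kernels of $\psi$ on them.

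The group $G$ is the quotient of $A*B$ by one relation for each cross edge $e=\{a,c\}$, where $a\in I$ and $c\in J$:
$$(ac^{-1})^{m_e}=(c^{-1}a)^{m_e}.$$
Write $z_e$ for this element of $G$. The relation says precisely that $(ac^{-1})^{m_e}$ commutes with $a$, or equivalently with $c$. The *wall subgroup* is
$$H=\langle K_A,\ K_B,\ z_e\ (e\text{ a cross edge})\rangle\le\ker\psi .$$
Since $\theta(z_e)=z_e^{-1}$, we have $\theta(H)=H$.

Fix $a_0\in I$ and $c_0\in J$, and put $s=a_0c_0^{-1}$. Note that $Ha=Ha_0$ for all $a\in I$, and $Hc=Hc_0$ for all $c\in J$.

**Lemma 2.1.** *The conditions $H=\ker\psi$, $\ Ha_0=Hc_0$ and $a_0H=c_0H$ are equivalent.*

*Proof.* The last two are exchanged by $\theta$, and the first implies them. Suppose that $Ha_0=Hc_0$, that is, $s\in H$. Then
$$a_0K_Aa_0^{-1}=K_A,\qquad a_0K_Ba_0^{-1}=sK_Bs^{-1},\qquad a_0z_ea_0^{-1}=(a_0a^{-1})z_e(a_0a^{-1})^{-1}$$
for $e=\{a,c\}$. So $a_0Ha_0^{-1}\le H$. Applying $\theta$ gives $a_0^{-1}Ha_0\le H$. As $G=\langle H,a_0\rangle$, the subgroup $H$ is normal and $G=H\langle a_0\rangle$. Hence $H=\ker\psi$. ∎

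For a cross edge $e=\{a,c\}$ put $\omega_e=(c^{-1}a)^{m_e-1}$. Since $z_e=a\omega_ec^{-1}\in H$, the right action on $H\backslash G$ satisfies
$$Ha_0\cdot\omega_e=Hc_0,\qquad Hc_0\cdot c^{-1}a=Ha_0.\tag{2}$$

**Proof of Theorem A.** Give $I$ the sign $+$ and $J$ the sign $-$, so that $\psi=\chi$. All cross edges are dead, so $\mathrm{Liv}(\chi)$ is disconnected.

Write the cycle as $a_1,c_1,\dots,a_n,c_n$, where $\{a_1,c_n\}$ has label $2m$ with $m$ odd. By (2), if $\{a,c\}$ has label 4, then $c^{-1}a$ interchanges $Ha_0$ and $Hc_0$. The element
$$r=c_n^{-1}a_1=(c_n^{-1}a_n)(c_{n-1}^{-1}a_n)^{-1}(c_{n-1}^{-1}a_{n-1})\cdots(c_1^{-1}a_2)^{-1}(c_1^{-1}a_1)$$
is a product of an odd number of such elements and their inverses. So $r$ also interchanges the two cosets.

As $m-1$ is even, $r^{m-1}$ fixes $Ha_0$. By (2) it sends $Ha_0$ to $Hc_0$. Thus $Ha_0=Hc_0$, and $H=\ker\chi$ by Lemma 2.1.

The subgraphs on $I$ and $J$ are connected and have no dead edges. So $K_A$ and $K_B$ are finitely generated by [MMV], and hence so is $H$. ∎

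Each $ac^{-1}$ lies in $K_AsK_B$, so in fact $\ker\chi=\langle K_A,K_B,s\rangle$. This gives the three generators stated for (1).

## 3. A proper wall subgroup obstructs fibring

Let $\chi$ be a real character of an arbitrary Artin group $G=A_\Gamma$. Suppose that the vertices with $\chi\neq0$ are partitioned into nonempty sets $I$ and $J$, and that all edges between $I$ and $J$ are dead.

Let $\mathcal H$ be the set of values of $|\chi|$ at the endpoints of these edges. For $h\in\mathcal H$, the vertices with $|\chi|=h$ span a cut graph $\Gamma_h$, with the signs of $\chi$. Denote its group, character and wall subgroup by $G_h$, $\psi_h$ and $H_h$.

**Proposition 3.1.** *If $H_h\ne\ker\psi_h$ for every $h\in\mathcal H$, then $[\chi]\notin\Sigma^1(G)$.*

*Proof.* The endpoints of an edge with odd label have the same $\chi$-value. So killing all generators with a given value of $|\chi|$ is a retraction onto the Artin group of the remaining graph. Membership in $\Sigma^1$ passes to quotients through which the character factors. We may therefore assume that $\chi$ vanishes at no vertex. We also obtain retractions $G\to G_h$. As before, replace the generators by letters on which $\chi$ is positive.

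*The module.* Through the retractions, $G$ acts on $M=\bigotimes_{h\in\mathcal H}\mathbb Z[G_h/H_h]$. Let $\widehat M$ consist of the formal series $\sum_{r\in\mathbb R}u_rT^r$, with $u_r\in M$, that have finitely many nonzero terms below any given exponent. Let $G$ act by $g(uT^r)=(gu)T^{r+\chi(g)}$.

For letters $a\in I$ and $c\in J$ of $\Gamma_h$, put
$$\alpha_h=\sum_{n\ge1}a^nH_h\,T^{nh},\qquad \gamma_h=\sum_{n\ge1}c^nH_h\,T^{nh}.$$
By the definition of $H_h$, these series do not depend on the choice of $a$ and $c$. Put
$$\xi=\bigotimes_{h\in\mathcal H}(\alpha_h-\gamma_h)\in\widehat M,$$
where $M=\mathbb Z$ and $\xi=1$ if $\mathcal H$ is empty. By Lemma 2.1 the first coefficient $aH_h-cH_h$ of each factor is nonzero. So $\xi\ne0$.

*An affine action.* Let $A*B$ act on $\widehat M$ by
$$g*u=g(u-\xi)+\xi\quad(g\in A),\qquad g*u=gu\quad(g\in B).$$
We claim that this action descends to $G$.

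Let $e=\{a,c\}$ be a cross edge of $\Gamma_h$, and put $\sigma=ac^{-1}$. We have $(1-a)\alpha_h=aH_hT^h=\sigma(1-c)\gamma_h$. Therefore
$$(1-a)(\alpha_h-\gamma_h)=(\sigma-1)\gamma_h .$$
The letters $a$ and $c$ act trivially on the other tensor factors of $M$. Hence $(1-a)\xi=(\sigma-1)\xi'$, where $\xi'$ is $\xi$ with its $h$-th factor replaced by $\gamma_h$. It follows that
$$\sigma*u=\sigma u+(1-a)\xi=\sigma(u+\xi')-\xi'.$$
The element $z_e$ lies in $H_h$ and commutes with $a$ and $c$, so it fixes $\xi$ and $\xi'$. Thus $\sigma^{m_e}*u=z_eu$, and this map commutes with $u\mapsto a*u$. This proves the claim.

*Conclusion.* Put $\delta(g)=g*0$. For every letter $v$ we have $\delta(gv)-\delta(g)=g\delta(v)$, and this series involves only exponents $\ge\chi(g)$.

Suppose that $[\chi]\in\Sigma^1(G)$. Translating paths shows that every set $\{\chi\ge r\}$ spans a connected subgraph. Choose $a\in I$ and $c\in J$, and let $h_0=\min(\chi(a),\chi(c))>0$. Join $c^n$ to $a^n$ within $\{\chi\ge nh_0\}$. Summing along this path shows that
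$$\delta(a^n)-\delta(c^n)=\xi-a^n\xi$$
involves only exponents $\ge nh_0$. The same is true of $a^n\xi$, and hence of $\xi$. As $n$ is arbitrary, $\xi=0$, a contradiction. ∎

## 4. A folding criterion

Fix a cut graph, and put $F=A*B$. We call $I$ and $J$ the two *colours*.

A *diagram* is a finite directed graph whose edges are labelled by letters. Each edge path has a *value* in $F$, where an edge traversed backwards contributes the inverse letter. A diagram is *faithful* if every nonempty reduced path has value $\ne1$. By the normal form theorem, it suffices to check this on paths of a single colour.

We use the following *move*, a variant of the folds of Stallings [St] and Arzhantseva–Olshanskii [AO]. Suppose that distinct vertices $v,v'$ are joined by a path of value 1 that traverses some edge $f$ exactly once. Delete $f$ and identify $v$ with $v'$.

This amounts to sliding the ends of $f$ along the path to $v$ and $v'$, and then contracting $f$. So a move induces a homotopy equivalence that preserves the values of paths.

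Let $\Theta_0$ be the diagram with two vertices $P,Q$ joined by one arc for each cross edge $e$. The arc reads $\omega_e$ from $P$ to $Q$.

**Proposition 4.1.** *Let $\Theta$ be obtained from $\Theta_0$ by moves.*

*(a) If $\Theta$ has a path of value 1 from $P$ to $Q$, then $H=\ker\psi$.*

*(b) Suppose that $\Theta$ is faithful, that $P\ne Q$ in $\Theta$, that all edges at $P$ have colour $J$, and that all edges at $Q$ have colour $I$. Then $H\ne\ker\psi$.*

*Proof.* (a) There is also such a path in $\Theta_0$. After reduction it is a concatenation of whole arcs. By (2) its value sends $Ha_0$ to $Hc_0$. Now apply Lemma 2.1.

(b) Let $\widehat H$ be the free product of $K_A$, $K_B$ and the free group on symbols $\zeta_e$, one for each cross edge. Define $j,j':\widehat H\to F$ to be the inclusions on $K_A$ and $K_B$, with
$$j(\zeta_e)=(ac^{-1})^{m_e},\qquad j'(\zeta_e)=(c^{-1}a)^{m_e}.$$

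*Step 1: $j$ is injective and $s\notin j(\widehat H)$.* The map $j$ is injective on $K_A*K_B$. That subgroup does not contain $s$, because all syllables of its elements have $\psi=0$.

Any other element of $\widehat H$ has the form $k_0\zeta_1k_1\cdots\zeta_nk_n$ with $n\ge1$. Here each $\zeta_i$ is some $\zeta_e^{\pm1}$, each $k_i$ lies in $K_A*K_B$, and $k_i\ne1$ whenever $\zeta_{i+1}=\zeta_i^{-1}$.

Write $j(\zeta_i)=p_i\omega_iq_i^{-1}$, where $(p_i,\omega_i,q_i)$ is $(a,\omega_e,c)$ or $(c,\omega_e^{-1},a)$. Regard $\omega_i$ as an oriented arc of $\Theta_0$. It starts at $P$ exactly when $p_i\in I$, and it ends at $P$ exactly when $q_i\in I$. The image of our element is $g_0\omega_1g_1\cdots\omega_ng_n$, where
$$g_0=k_0p_1,\qquad g_i=q_i^{-1}k_ip_{i+1}\quad(0<i<n),\qquad g_n=q_n^{-1}k_n .$$

Letters have $\psi=1$, while the syllables of $k_i$ have $\psi=0$. This has three consequences.

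- The elements $g_0$ and $g_n$ are nontrivial.
- If $g_i\ne1$, its normal form begins in the colour of $q_i$ (for $i>0$) and ends in the colour of $p_{i+1}$ (for $i<n$).
- If $g_i=1$, then $q_i$ and $p_{i+1}$ have the same colour, so $\omega_i\omega_{i+1}$ is a path in $\Theta_0$. This path is reduced, since otherwise $\zeta_{i+1}=\zeta_i^{-1}$, $p_{i+1}=q_i$ and $k_i=1$.

Delete the trivial $g_i$. Each maximal string $\omega_i\cdots\omega_l$ is then a nonempty reduced path in $\Theta_0$ with ends in $\{P,Q\}$. The map $\Theta_0\to\Theta$ is a homotopy equivalence and keeps $P$ and $Q$ distinct. So the image of the string tightens to a nonempty reduced path in $\Theta$.

By faithfulness, the maximal one-coloured subpaths of this path give the normal form of its value. This normal form begins in the colour opposite to that of $p_i$ and ends in the colour opposite to that of $q_l$.

Hence the normal forms of the strings and of the nontrivial $g_i$ concatenate to a normal form with at least three syllables. The image is therefore neither 1 nor $s$.

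*Step 2: an HNN splitting of $G$.* The maps $j'$ and $\theta j$ differ by an automorphism of $\widehat H$, so $j'$ is also injective.

Put $L=K_A*K_B*\langle s\rangle$ and $t=a_0$. We have $A=K_A\rtimes\langle a_0\rangle$, $B=K_B\rtimes\langle c_0\rangle$ and $c_0=s^{-1}t$. Thus $F$ is an HNN extension of $L$, in which $t$ conjugates $K_A*K_B$ to $K_A*sK_Bs^{-1}$.

The subgroup $L\le F$ contains $ac^{-1}$ and $t(c^{-1}a)t^{-1}=s(c_0c^{-1})(aa_0^{-1})$. So $j$ and the map $j''(x)=tj'(x)t^{-1}$ are both injections $\widehat H\to L$. Adding the cross relations to the HNN presentation of $F$ gives
$$G=\langle L,t\mid t\,j(x)\,t^{-1}=j''(x)\ \ (x\in\widehat H)\rangle .$$
This is again an HNN extension, so $L$ embeds in $G$. The embedding carries $j(\widehat H)$ onto $H$. By Step 1, $s\notin H$. ∎

Call a cross edge *short* if its label is 4, and *long* otherwise. Consider the letters that meet a cross edge, and divide them into *classes*: the connected components under short edges. Write $[v]$ for the class of $v$.

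**Lemma 4.2.** *If the short edges form a forest, then moves transform $\Theta_0$ into the following diagram $\Theta_1$. It has vertices $P$ and $Q$, one vertex for each class, and:*

- *an edge $[c]\to P$ labelled $c$, for each $c\in J$ that meets a cross edge;*
- *an edge $[a]\to Q$ labelled $a$, for each $a\in I$ that meets a cross edge;*
- *an arc from $[c]$ to $[a]$ reading $(ac^{-1})^{m_e-2}$, with new interior vertices, for each long edge $e=\{a,c\}$.*

*Proof.* Fold together the first edges of arcs that have equal labels, and do the same with the last edges. The result is $\Theta_1$. A fold is a move unless its two edges already share both endpoints, in which case it raises the Euler characteristic.

Let $N$ be the number of cross edges. The graph $\Theta_1$ can be obtained from two disjoint stars joined by $N$ arcs, by contracting the arcs of the short edges. These arcs form a forest. So $\Theta_1$ has Euler characteristic $2-N$, as does $\Theta_0$. Hence every fold was a move. ∎

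## 5. Proofs of Theorem C and Corollary D

**Proof of Theorem C.** By [MMV], it suffices to show that $[\chi]\notin\Sigma^1$ when $\mathrm{Liv}(\chi)$ is disconnected. Let $I$ be the vertex set of one component, and let $J$ consist of the remaining vertices of $\mathrm{Liv}(\chi)$. By Propositions 3.1 and 4.1(b), it suffices to prove that $\Theta_1$ is faithful for a cut graph whose short edges are disjoint.

In that case each class has at most one letter of each colour. Since $\Gamma$ is simple, no long edge joins two letters of the same class. It follows that no two edges at a vertex of $\Theta_1$ have the same label. Also, each vertex is a source or a sink.

The components of the $I$-coloured subgraph are single edges, stars centred at class vertices, and one tree of radius at most 2 about $Q$. The $J$-coloured subgraph is similar. So a nonempty reduced one-coloured path reads a freely reduced word of length at most 4 whose exponents alternate in sign.

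Such a word is nontrivial. If its length is odd, then $\psi\neq0$ on it. Otherwise, cyclically reduce it to a word of length 2 or 4. If some letter now occurs exactly once, the word is nontrivial because that letter is not generated by the others.

The only remaining forms are $(xy^{-1})^2$ and $(x^{-1}y)^2$ with $x\ne y$. These are nontrivial because $\langle x,y\rangle$ is torsion-free. ∎

**Proof of Corollary D.** If $4\notin S$, apply Theorem C. If $S$ contains no number $4k+2\ge6$, apply [EM] with the prime 2. Otherwise apply Theorem A to the complete graph on four vertices with five labels 4 and one label $4k+2$. ∎

## 6. Undecidability

We use the following result.

**Theorem** (Kazachkov [Ka, Theorem 7.2]). *There is a right-angled Artin group $R$ with a fixed finitely generated free subgroup $U_0$ whose membership problem is undecidable.*

Given a word $g$ in the generators of $R$, we will construct a cut graph in which $H=\ker\psi$ if and only if $g\in U_0$.

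We twice use the following test for faithfulness. Suppose that the fundamental group of a connected diagram injects under the value map, with image $U$. Paths from the base point assign a right coset of $U$ to each vertex. If these cosets are distinct, then the diagram is faithful.

### 6.1. Encoding membership in a diagram

**Lemma 6.1.** *From $g$ one can compute a right-angled Artin group $R'$, a diagram $\Lambda$ labelled by its generators, and distinct source vertices $o,o'$ of $\Lambda$, with the following properties.*

1. *Every vertex is a source or a sink. Each sink has exactly two edges, with distinct labels and distinct origins.*
2. *If $g\in U_0$, then some path from $o$ to $o'$ has value 1.*
3. *If $g\notin U_0$, then $\Lambda$ is faithful.*

*Proof.* Embed $R$ in $R\times\langle t\rangle$ by sending each generator $r$ to $rt^{-1}$. Then $g$, and each member of a fixed free basis of $U_0$, becomes an alternating word $W=x_1x_2^{-1}\cdots x_{2n-1}x_{2n}^{-1}$.

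For each of these words adjoin four new central generators $b_1,\dots,b_4$. This defines $R'$. Put $\beta=b_1b_2^{-1}$ and $\gamma=b_3b_4^{-1}$, and replace $W$ by
$$W^*=\beta x_1\beta x_2^{-1}\beta\cdots x_{2n}^{-1}\beta\cdot\gamma\beta^{-(2n+1)}\gamma^{-1}.$$
Here $\beta$ is spelled $b_2^{-1}b_1$ when it follows a positive letter. The word $W^*$ is alternating, freely reduced, and equal to $W$ in $R'$.

Let $\Lambda$ consist of loops at $o$ reading the modified basis words, together with an arc from $o$ to $o'$ reading $g^*$. Properties 1 and 2 are clear.

The $b$-exponents along each $W^*$ trace a simple closed curve in its own copy of $\mathbb Z^4$. They stay constant only across single $x$-edges, where the total exponent changes. The $b$-exponents and the total exponent vanish on $U_0$. So they distinguish the cosets of any two vertices, except for the pair $o,o'$. The cosets of this pair are $U_0$ and $U_0g$. This proves property 3. ∎

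### 6.2. A gadget

Consider the Artin groups
$$D_0=\langle x,x',y,y'\mid xyx=yxy,\ [x',y]=[x,y']=[x',y']=1\rangle,\qquad D=D_0\times\langle u\rangle .$$
Let $\psi$ denote total exponent. Put
$$\mu=x^{-1}x',\qquad \nu=y^{-1}y',\qquad \kappa=yx^{-1},\qquad U=\langle\mu,\nu\rangle .$$

**Lemma 6.2.** *(i) $\kappa\in U$. (ii) $Ux^{-1}\ne Uy^{-1}$. (iii) $U$ is free on $\mu,\nu$.*

*Proof.* (i) Put $\mu_1=\nu\mu\nu^{-1}$. The commutation relations give $\mu_1=y^{-1}\mu y=y^{-1}x^{-1}yx'$. The braid relation then gives $\mu\mu_1^{-1}=x^{-1}y^{-1}xy=\kappa$.

(ii) The assignments
$$x=(1\,2\,3\,4),\qquad y=(1\,2\,4\,3),\qquad x'=y^2,\qquad y'=x^2$$
define a right action of $D_0$ on four points. The subgroup $U$ fixes 1, whereas $1\cdot x^{-1}=4$ and $1\cdot y^{-1}=3$.

(iii) Let $E$ be the HNN extension of the braid group $\langle x,y\rangle$ with stable letter $x'$ centralising $\langle y\rangle$. Then $D_0$ is the HNN extension of $E$ with stable letter $y'$ centralising $S=\langle x,x'\rangle$. Put $V=\langle\mu,\kappa\rangle=\langle\mu,\mu_1\rangle\le E$. We claim:
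$$V\text{ is free of rank 2, and }\ V\cap y^jSy^{-j}=y^j\langle\mu\rangle y^{-j}\ \text{ for }j=0,-1.\tag{3}$$

Assume (3). The abstract free group on $\mu,\nu$ is the HNN extension of $V$ with relation $\nu\mu\nu^{-1}=\mu_1$. For $v\in V$ we have
$$\nu v\nu^{-1}=y^{-1}(y'vy'^{-1})y,\qquad \nu^{-1}v\nu=y'^{-1}(yvy^{-1})y'.$$
By (3), words that are Britton-reduced in $\nu$ therefore map to words that are Britton-reduced in $y'$. This gives (iii).

To prove (3), represent the braid group by
$$x\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad y\mapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix},\qquad\text{so that}\quad \kappa\mapsto\begin{pmatrix}1&-1\\-1&2\end{pmatrix}.$$
In particular $\kappa$ has infinite order, and $\langle x\rangle\cap\langle y\rangle=1$.

If the matrix of a braid $b$ has first column $(p,q)$, put $N(b)=p^2-pq-q^2$. Direct calculation gives $N(\kappa b)=N(b)=N(bx)$, and
$$N(x^{-1}y^l)=l^2+3l+1,\qquad N(y^l)=1+l-l^2 .$$

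Take a freely reduced word $v=\kappa^{n_0}\mu^{\epsilon_1}\kappa^{n_1}\cdots\mu^{\epsilon_r}\kappa^{n_r}$ with $\epsilon_i=\pm1$. It equals
$$g_0x'^{\epsilon_1}g_1\cdots x'^{\epsilon_r}g_r,\qquad g_i=x^{\alpha_i}\kappa^{n_i}x^{-\beta_i}.$$
Here $\alpha_i=1$ if $\epsilon_i=-1$, and $\beta_i=1$ if $\epsilon_{i+1}=1$. All other $\alpha_i$ and $\beta_i$, including $\alpha_0$ and $\beta_r$, are 0.

If $\epsilon_i=-\epsilon_{i+1}$, then $g_i$ is conjugate to $\kappa^{n_i}\neq1$. Since $\psi(g_i)=0$, it does not lie in $\langle y\rangle$. So this expression is Britton-reduced, and $V$ is free of rank 2.

Now suppose $v=y^jfy^{-j}$, with $f\in S$ and $j\in\{0,-1\}$. Freely reduced words in $x,x'$ are Britton-reduced. By the normal form theorem, the freely reduced word for $f$ is $x^{k_0}x'^{\epsilon_1}x^{k_1}\cdots x'^{\epsilon_r}x^{k_r}$, and
$$g_i=y^{j_i}x^{k_i}y^{-j_{i+1}}$$
for some integers $j_i$ with $j_0=j_{r+1}=j$. Consequently
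$$N(x^{-\alpha_i}y^{j_i})=N(x^{-\beta_i}y^{j_{i+1}})\qquad(0\le i\le r).\tag{4}$$

Form a graph with vertex set $\mathbb Z$ and, for each $l\in\mathbb Z$, an edge $e_l$ from $l^2+3l+1$ to $1+l-l^2$. By (4), $e_{j_1}^{\epsilon_1}\cdots e_{j_r}^{\epsilon_r}$ is a closed path based at $N(y^j)=\pm1$. It is reduced. Indeed, a backtrack would give $\epsilon_i=-\epsilon_{i+1}$ and $k_i=\psi(g_i)=0$, although the word for $f$ is reduced.

All origins of edges are $\ge-1$, and all termini are $\le1$. Hence:

- For $l\ge1$, the origin of $e_l$ is at least 5, and the only other edge there is $e_{-3-l}$.
- For $l\le-2$, the terminus of $e_l$ is at most $-5$, and the only other edge there is $e_{1-l}$.

So if the path uses $e_l$ with $l\notin\{0,-1\}$, it also uses such an edge with larger $|l|$. This is impossible for a finite path. The remaining edges $e_0$ and $e_{-1}$ are loops at $1$ and $-1$, respectively. Hence all $j_i$ equal $j$.

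It follows that $k_i=\psi(g_i)=\alpha_i-\beta_i$. So $f=\mu^{\epsilon_1}\cdots\mu^{\epsilon_r}\in\langle\mu\rangle$. The reverse inclusion in (3) is clear. ∎

Let $\Delta$ be the diagram with vertices $O,X,Y,Z,M$ and the six edges
$$X\xrightarrow{x,\ x'}O,\qquad Y\xrightarrow{y,\ y'}O,\qquad Z\xrightarrow{u}O,\qquad Z\xrightarrow{x}M .$$
This diagram is faithful over $D$. Its fundamental group at $O$ maps isomorphically to $U$, by (iii). Its vertices have cosets $U$, $Ux^{-1}$, $Uy^{-1}$, $Uu^{-1}$ and $Uu^{-1}x$. These are distinguished by $\psi$, the $u$-exponent and (ii).

### 6.3. The Artin group

We now build a cut graph $\Gamma$ from $\Lambda$. All vertices of $I$ have sign $+$, and all vertices of $J$ have sign $-$. Because of $\theta$, the letters within each colour satisfy the usual Artin relations.

The classes will be indexed by the sources of $\Lambda$, the generators of $R'$, and one further symbol $*$.

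**Principal letters.** For each index $X$, take letters $a_X\in I$ and $c_X\in J$, joined by an edge labelled 4. If generators $\rho,\rho'$ of $R'$ are adjacent in its defining graph, join $a_\rho$ and $a_{\rho'}$ by an edge labelled 2. We identify $a_\rho$ with $\rho$.

To *put a new letter in class $X$* means to join it, by an edge labelled 4, to the principal letter of $X$ of the other colour.

**Letters for the sinks.** Suppose that a sink of $\Lambda$ receives an edge labelled $\rho$ from the source $i$, and an edge labelled $\rho'$ from the source $k$. For each such sink, add the following new letters and edges.

- Add to $J$ a copy of the defining graph of $D$. Put $x,x'$ in class $i$, put $y,y'$ in class $k$, and put $u$ in class $\rho$.
- Add to $I$ another copy, written with tildes. Put $\tilde x,\tilde x'$ in class $\rho$, put $\tilde y,\tilde y'$ in class $\rho'$, and put $\tilde u$ in class $k$.
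- Add a letter $d$ to $J$, and put it in class $k$.
- Add the four edges $\{a_\rho,x\}$, $\{\tilde x,y\}$, $\{\tilde y,d\}$ and $\{a_{\rho'},d\}$, each labelled 6.

**The test edge.** Join $a_o$ and $c_{o'}$ by an edge labelled 6.

**Cones.** Join $a_*$ to every other vertex of $I$, and $c_*$ to every other vertex of $J$, by edges labelled 3.

The graph $\Gamma$ is simple, has labels in $\{2,3,4,6\}$, and is computable from $g$. Its short edges form a forest, with one tree for each index.

**Proposition 6.3.** *For this cut graph, $H=\ker\psi$ if and only if $g\in U_0$.*

*Proof.* Start with the diagram $\Theta_1$ of Lemma 4.2. An edge $\{a,c\}$ labelled 6 contributes an arc $[c]\xrightarrow{a}\bullet\xleftarrow{c}[a]$. So the test edge contributes
$$o'\xrightarrow{a_o}M_0\xleftarrow{c_{o'}}o,$$
and each sink of $\Lambda$ contributes four arcs:
$$i\xrightarrow{a_\rho}M_1\xleftarrow{x}\rho,\qquad k\xrightarrow{\tilde x}M_2\xleftarrow{y}\rho,$$
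$$k\xrightarrow{\tilde y}M_3\xleftarrow{d}\rho',\qquad k\xrightarrow{a_{\rho'}}M_4\xleftarrow{d}\rho' .$$

For each sink, make three moves.

1. By Lemma 6.2(i), the edges $x,x',y,y'$ at $P$ carry a loop of value $\kappa$. Go from $M_2$ through $\rho$ to $P$, around this loop, and back through $\rho$ to $M_1$. This path has value $y^{-1}u\kappa u^{-1}x=1$. Delete the $y$-edge into $M_2$, and identify $M_2$ with $M_1$.
2. In the same way, using $k$, $Q$ and the letters with tildes, delete the $\tilde y$-edge into $M_3$ and identify $M_3$ with $M_2$.
3. Fold the two $d$-edges leaving $\rho'$. This identifies $M_4$ with $M_3$.

Call the resulting diagram $\Theta$. It contains a copy of $\Lambda$, whose sinks are the merged vertices. We still have $P\ne Q$, and the edges at $P$ and $Q$ have not changed.

*Suppose $g\in U_0$.* Then there is a path $\lambda$ of value 1 from $o'$ to $o$. The path
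$$P\to o'\xrightarrow{\lambda}o\to M_0\to o'\xrightarrow{\lambda}o\to Q$$
has value $c_{o'}^{-1}c_{o'}a_o^{-1}a_o=1$. By Proposition 4.1(a), $H=\ker\psi$.

*Suppose $g\notin U_0$.* We show that $\Theta$ is faithful. First omit the two edges labelled $a_*$ and $c_*$. The subgroup of $F$ generated by the remaining letters is a free product. Its factors are $R'$, the copies of $D$, and an infinite cyclic group for each other letter. It suffices to check the subdiagram labelled by each factor.

- For $R'$, the subdiagram is the disjoint union of $\Lambda$ and a star at $Q$ with distinct labels. It is faithful by Lemma 6.1.
- For a copy of $D$, the subdiagram is a copy of $\Delta$, because the three classes involved are distinct.
- For a cyclic factor, the subdiagram is one edge or two disjoint edges.

Now restore the two omitted edges. The $a_*$-edge ends in a leaf of the $I$-coloured subgraph. A reduced $I$-coloured path that uses it once has nontrivial value, because $a_*$ is not generated by the other letters. If such a path uses it twice, its value is conjugate to that of a nonempty reduced loop avoiding it, and so is nontrivial. The same argument applies to $c_*$.

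Thus $\Theta$ is faithful, and Proposition 4.1(b) gives $H\ne\ker\psi$. ∎

**Proof of Theorem B.** The sets $I$ and $J$ span connected subgraphs with constant sign. So $K_A$, $K_B$ and $H$ are finitely generated.

If $g\in U_0$, then $\ker\psi=H$ is finitely generated, so $[\pm\psi]\in\Sigma^1(A_\Gamma)$. If $g\notin U_0$, then $[\psi]\notin\Sigma^1(A_\Gamma)$ by Propositions 6.3 and 3.1. By Kazachkov's theorem, this proves the second assertion.

Because of the cone edges labelled 3, every character is constant on $I$ and constant on $J$. Consider a nonzero character that is not a multiple of $\psi$. Its living subgraph is $\Gamma$, the subgraph on $I$, or the subgraph on $J$. Each of these is connected. Each is also dominant, since every vertex meets a cross edge. So the character lies in $\Sigma^1(A_\Gamma)$ by [MMV].

By [BNS], the commutator subgroup of $A_\Gamma$ is therefore finitely generated if and only if $[\pm\psi]\in\Sigma^1(A_\Gamma)$. This holds if and only if $g\in U_0$. ∎

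## References

[A] K. Almeida, *The BNS-invariant for Artin groups of circuit rank 2*, J. Group Theory 21 (2018), 189–228.

[AK1] K. Almeida, D. Kochloukova, *The Σ¹-invariant for Artin groups of circuit rank 1*, Forum Math. 27 (2015), 2901–2925.

[AK2] K. Almeida, D. Kochloukova, *The Σ¹-invariant for some Artin groups of rank 3 presentation*, Comm. Algebra 43 (2015), 702–718.

[AO] G. Arzhantseva, A. Olshanskii, *The class of groups all of whose subgroups with lesser number of generators are free is generic*, Math. Notes 59 (1996), 350–355.

[BNS] R. Bieri, W. Neumann, R. Strebel, *A geometric invariant of discrete groups*, Invent. Math. 90 (1987), 451–477.

[E] M. Escartín-Ferrer, *On the Σ¹ and Σ²-invariants of Artin groups*, arXiv:2501.08692.

[EM] M. Escartín-Ferrer, C. Martínez-Pérez, *On the Σ-invariants of Artin groups satisfying the K(π,1)-conjecture*, J. London Math. Soc. 109 (2024); arXiv:2309.03091.

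[FV] S. Friedl, S. Vidussi, *Symplectic S¹×N³, subgroup separability, and vanishing Thurston norm*, J. Amer. Math. Soc. 21 (2008), 597–610.

[Ka] I. Kazachkov, *The membership problem for right-angled Artin groups and mapping class groups*, arXiv:2611.37215.

[Ko] D. Kochloukova, *On the Bieri–Neumann–Strebel–Renz Σ¹-invariant of even Artin groups*, Pacific J. Math. 312 (2021), 149–169.

[LS] R. Lyndon, P. Schupp, *Combinatorial Group Theory*, Springer, 1977, Chapter IV.

[M] J. Meier, *Geometric invariants for Artin groups*, Proc. London Math. Soc. 74 (1997), 151–173.

[MMV] J. Meier, H. Meinert, L. VanWyk, *On the Σ-invariants of Artin groups*, Topology Appl. 110 (2001), 71–81.

[MV] J. Meier, L. VanWyk, *The Bieri–Neumann–Strebel invariants for graph groups*, Proc. London Math. Soc. 71 (1995), 263–280.

[Si] J.-C. Sikorav, *Homologie de Novikov associée à une classe de cohomologie réelle de degré un*, thesis, Orsay, 1987.

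[St] J. Stallings, *Topology of finite graphs*, Invent. Math. 71 (1983), 551–565.

[vdL] H. van der Lek, *The homotopy type of complex hyperplane complements*, thesis, Nijmegen, 1983.
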